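\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lm}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\tr}{tr}

\title[Lipschitz continuity in the plane]{Lipschitz continuity for minima\\ of arbitrary convex problems in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the functional $\int[F(\nabla u)+f\,u]$ in dimension two, with $f$ bounded and $F$ an {\it arbitrary} superlinear convex function. We prove that local minimizers are locally Lipschitz, and that minimizers on convex sets are globally Lipschitz under the bounded slope condition. Neither ellipticity nor growth conditions are needed. Both results follow from a bound on the stress $\nabla F(\nabla u)$ with a constant independent of $F$, which we obtain by Morse theory. Examples with quadratic growth show that the results fail for unbounded $f$, and in every dimension $N\ge 3$.
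\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{11cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

\subsection{Aim of the paper}
Let $\Omega\subset\R^2$ be a bounded open set. Several models in torsion, optimal design and congested transport lead to the problem
\begin{equation}
\tag{$P$}\label{P}
\min\left\{\mathcal F(u):=\int_\Omega\Big[F(\nabla u)+f\,u\Big]\,dx\ :\ u-\varphi\in W^{1,1}_0(\Omega)\right\},
\end{equation}
where $f$ is a bounded load and $F$ is a convex function, often with corners and flat parts. For the existence of a solution one only needs $F$ to be {\it superlinear}, that is, $F(z)/|z|\to+\infty$ as $|z|\to\infty$. On the other hand, the known Lipschitz estimates require some quantitative strict convexity of $F$, or some special structure. Our aim is to show that in the plane these requirements can be dropped altogether: {\it the hypotheses on $F$ which give existence also give Lipschitz continuity}.

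\subsection{A glimpse of Hilbert--Haar theory}
Suppose that $\Omega\subset\R^N$ is convex and that $\varphi$ satisfies the bounded slope condition (Definition \ref{def:bsc}). If $f\equiv0$, then \eqref{P} has a Lipschitz solution for every convex $F$, see \cite{Mi,Ce1} and \cite[Chapter 1]{Gi}. The reason is that affine functions and translates of a minimizer are again minimizers, so that the comparison principle applies to them.

A variable load destroys the invariance under translations. Stampacchia \cite{St} compensated for this by assuming that $F$ is uniformly convex. Bousquet and Brasco \cite{BB} proved that uniform convexity is only needed outside a ball, with a modulus which for smooth $F$ reads
\begin{equation}\label{BB}
|z|\,\lambda_{\min}\big(D^2F(z)\big)\to+\infty\qquad\text{as }|z|\to\infty.
\end{equation}
They point out that this leaves aside Lagrangians as simple as $\sum_i|z_i|^p$ and $|z|\log(1+|z|)$. It is thus natural to ask whether any assumption of this kind is needed. We will see that the answer depends on the dimension.

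\subsection{Main results}
We denote by $B_R$ an open ball of radius $R$, centered at the origin when it is a set of gradients. We write $F^*$ for the Legendre transform of $F$.

\begin{main}
Let $\Omega\subset\R^2$ be a bounded convex open set and $f\in L^\infty(\Omega)$. Let $\varphi:\R^2\to\R$ be a Lipschitz function satisfying the bounded slope condition of rank $K\geq0$ on $\partial\Omega$. Let $F:\R^2\to\R\cup\{+\infty\}$ be convex, lower semicontinuous, superlinear, and finite in a neighborhood of $\{|z|\le K\}$. Set
\[
S_K=\max\{|\tau|\ :\ \tau\in\partial F(z),\ |z|\le K\}.
\]
Then \eqref{P} has a solution, and all its solutions are Lipschitz continuous on $\overline\Omega$. Moreover, there is a vector field $\sigma$ such that for every solution $u$
\begin{equation}\label{EL}
\dv\sigma=f,\qquad \sigma\in\partial F(\nabla u)\ \text{ a.e. in }\Omega,
\end{equation}
and
\begin{equation}\label{Linfty}
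\|\sigma\|_{L^\infty(\Omega)}\le S_K+2\,\diam(\Omega)\,\|f\|_{L^\infty(\Omega)}.
\end{equation}
For every $1<q<\infty$ we also have
\begin{equation}\label{Lq}
\big\|(|\sigma|-S_K)_+\big\|_{L^q(\Omega)}\le\frac{2\,q}{q-1}\,\diam(\Omega)\,\|f\|_{L^q(\Omega)}.
\end{equation}
\end{main}

\begin{oss}
Since $\nabla u\in\partial F^*(\sigma)$, estimate \eqref{Linfty} gives an explicit Lipschitz constant. When $\varphi=0$ and $\nabla F(0)=0$, the bounds on $\sigma$ do not depend on $F$ at all.

Gradient constraints are allowed. If $F(z)=|z|^2/2$ on a closed convex neighborhood of the origin and $F=+\infty$ elsewhere, we obtain a bounded Lagrange multiplier for the elastic-plastic torsion problem, with any yield criterion and any bounded load. The case of a circular criterion and a constant load is due to Brezis \cite{Bre}. Also, for $\varphi=0$ the field $\sigma$ minimizes $\int F^*(\sigma)$ under the constraint $\dv\sigma=f$. Thus \eqref{Lq} is an analogue, for general convex costs and free flux through $\partial\Omega$, of the $L^q$ estimates for the transport density \cite{DEP}.
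\end{oss}

The same method gives an interior result. We say that $u\in W^{1,1}_{\rm loc}(\Omega)$ is a {\it local minimizer} if $F(\nabla u)\in L^1_{\rm loc}(\Omega)$ and $u$ solves \eqref{P} on every disc $B\Subset\Omega$, with its own boundary values.

\begin{teo}\label{teo:local}
Let $\Omega\subset\R^2$ be open, $f\in L^\infty_{\rm loc}(\Omega)$, and let $F:\R^2\to\R$ be convex and superlinear. Then every local minimizer $u$ is locally Lipschitz. For concentric discs $B_{R/4}\subset B_R\Subset\Omega$, the norm $\|\nabla u\|_{L^\infty(B_{R/4})}$ is bounded in terms of $F$, $R^{-2}\|\nabla u\|_{L^1(B_R)}$ and $R\,\|f\|_{L^\infty(B_R)}$. If $c_0\,|z|^p\le F(z)\le|z|^p$ for some $p>1$ and $c_0>0$, then
\begin{equation}\label{pgrowth}
\|\nabla u\|_{L^\infty(B_{R/4})}\le C(p,c_0)\left[\frac1{R^2}\int_{B_R}|\nabla u|\,dx+\Big(R\,\|f\|_{L^\infty(B_R)}\Big)^{\frac1{p-1}}\right].
\end{equation}
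\end{teo}

Thus the gradient estimate for the $p$-Laplacian holds in the plane for every convex function of $p$-growth. The next result shows that neither the assumption on $f$ nor the one on the dimension can be relaxed.

\begin{prop}\label{prop:examples}
Let $\Omega$ be the unit ball of $\R^N$ and $\varphi=0$. In each of the following cases there exist $f$ and a convex function $F$ with $|z|^2/C-C\le F(z)\le C\,(1+|z|^2)$, such that \eqref{P} has solutions but none of them is locally Lipschitz:
\begin{itemize}
\item[(i)] $N=2$ and $f\in L^q(\Omega)$ for every $q<\infty$;
\item[(ii)] $N\ge3$ and $f\in L^\infty(\Omega)$.
\end{itemize}
\end{prop}

\subsection{Steps of the proof}
By approximation, we work with a smooth uniformly convex $F$ and look for estimates which do not involve $D^2F$.

The first step contains the main idea. Assume that $F(0)=0=\min F$. We prove that every smooth doubly periodic function $u$ satisfies
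\begin{equation}\label{landau}
F^*\big(\nabla F(\nabla u)\big)\le\frac12\,\big\|\dv\nabla F(\nabla u)\big\|_{L^\infty}\,\osc u.
\end{equation}
For $F(z)=|z|^2/2$ and functions of one variable, this is the Landau--Hadamard inequality with its sharp constant. If $\tau$ is a value of $\nabla F(\nabla u)$ violating \eqref{landau}, we consider the function of four variables
\[
u(x)-u(y)+\frac{F^*\big(\tau-\mu\,(x-y)\big)-F^*(\tau)}{\mu}.
\]
Doubling the variables is a classical way to obtain Lipschitz bounds \cite{IL}, and rescalings of $F^*$ were used as barriers by Cellina \cite{Ce2}. However, we do not look at maximum points. The function above vanishes on the diagonal and has a {\it saddle point} there. We show that it has no critical points of index $3$ or $4$, by the linear algebra which Andreotti and Frankel \cite{AF} used for Stein manifolds. Morse theory then rules out the saddle point.

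In the second step, one-dimensional barriers turn \eqref{landau} into \eqref{Linfty} for affine boundary data. This yields a family of solutions with the same load $f$, with almost constant stress, and with any prescribed gradient at a given point.

In the third step, these solutions play the role that affine functions have when $f\equiv0$. We compare a minimizer with a tangent member of the family and count the sign changes of the difference, as in the classical planar arguments of Rad\'o and Finn (see \cite[Chapter 12]{GT} and \cite{Fi}). This gives both the global and the interior estimate. Finally, \eqref{Lq} follows from \eqref{Linfty} by a nonlinear variant of the obstacle decomposition of \cite{OSS}.

\subsection{Comparison with previous results}
For global regularity, the closest results are \cite{BB} and \cite{FT,GT1}. In the last two, uniform convexity is required only in suitable regions. A one-sided bounded slope condition is treated in \cite{GT2}, for $F$ uniformly convex outside a ball. These papers work in any dimension, so our results do not contain theirs. Proposition \ref{prop:examples} shows that for $N\ge3$ some hypothesis beyond convexity and growth is indeed necessary.

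The literature on interior Lipschitz estimates is very large. We mention \cite{FFM} for uniform convexity at infinity, \cite{Ma,BM} for nonuniformly elliptic problems, and \cite{BBLV,LOS} for orthotropic ones. All these results use bounds on $D^2F$, possibly in a weak form, or a special structure. Under such assumptions one can often allow unbounded loads, see \cite{BM}. This is not possible in our generality. Superlinearity cannot be removed from Theorem \ref{teo:local} either, by a recent planar example of De Filippis \cite{DF}. In dimension two, there is also a $C^1$ theory for very degenerate equations \cite{DS,LT}, in which solutions are assumed to be Lipschitz from the start.

Lastly, the left-hand side of \eqref{landau} is the quantity appearing in gradient bounds of Modica type \cite{CGS,CFV}. Those bounds concern functions $F$ of a norm and sources depending on $u$ only, and they are obtained by differentiating the equation. Here the source is any bounded function of $x$.

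\subsection{Plan of the paper}
Section \ref{sec:2} collects some known facts. We prove \eqref{landau} in Section \ref{sec:3}. The Main Theorem is proved for regular Lagrangians in Section \ref{sec:4} and in general in Section \ref{sec:5}. Section \ref{sec:6} deals with local minimizers, and Section \ref{sec:7} with lower order terms $G(x,u)$. The examples are constructed in the Appendix.

\section{Preliminaries}\label{sec:2}

\subsection{The bounded slope condition}

\begin{definition}\label{def:bsc}
A function $\varphi$ satisfies the {\it bounded slope condition of rank $K$} on $\partial\Omega$ if to each $y\in\partial\Omega$ one can associate two vectors $\zeta_y^\pm$ of norm at most $K$, with
\[
\langle\zeta^-_y,x-y\rangle\le\varphi(x)-\varphi(y)\le\langle\zeta_y^+,x-y\rangle\qquad\text{for all }x\in\partial\Omega.
\]
\end{definition}

We will use it through the following form of the classical three point condition.

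\begin{lm}\label{lm:three}
Let $\Omega$ and $\varphi$ be as in the Main Theorem, and let $\ell$ be an affine function with gradient $\xi$. Suppose that $\varphi-\ell$ either vanishes on $\partial\Omega$, or is alternately positive and negative at four cyclically ordered points of $\partial\Omega$. Then $|\xi|\le K$.
\end{lm}

\begin{proof}
We first claim that $\varphi-\ell$ has three zeros $y_1,y_2,y_3\in\partial\Omega$ which are not collinear. In the first case this is clear. In the second one, take four zeros separating the four given points. If they were collinear, they would span a segment contained in $\partial\Omega$. The bounded slope condition forces $\varphi$ to be affine on such a segment, so $\varphi=\ell$ there. This is impossible, as the segment contains one of the given points.

In any triangle, there is a vertex $y_i$ such that $\xi$ or $-\xi$ is a nonnegative combination of the vectors $y_j-y_i$. Since
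\[
\langle\zeta^-_{y_i}-\xi,y_j-y_i\rangle\le0\le\langle\zeta^+_{y_i}-\xi,y_j-y_i\rangle,
\]
we get $|\xi|^2\le\langle\zeta^+_{y_i},\xi\rangle$ or $|\xi|^2\le\langle\zeta^-_{y_i},\xi\rangle$.
\end{proof}

\subsection{Convex functions}
Let $F$ be as in the Main Theorem. By adding a constant, we always assume that $F\ge0$. We set
\[
M_F(t)=\sup_{|z|\le t}F(z),\qquad M_{F^*}(t)=\sup_{|\tau|\le t}F^*(\tau)=\sup_{z}\big(t\,|z|-F(z)\big).
\]
The second function is finite by superlinearity. If $\tau\in\partial F(z)$, the subgradient inequality on the ball of radius $t$ gives
\begin{equation}\label{sub1}
\langle\tau,z\rangle\ge F(z)+t\,|\tau|-M_F(t),\qquad t\geq0.
\end{equation}
The choices $t=|z|+1$ and $t=0$ yield respectively
\begin{equation}\label{sub2}
|\tau|\le M_F(|z|+1),\qquad |z|\le F(0)+M_{F^*}(|\tau|+1).
\end{equation}

We call $F$ {\it regular} if it is smooth and the eigenvalues of $D^2F$ lie between two positive constants. Then $F^*$ is regular as well, and $\nabla F^*$ is the inverse of $\nabla F$. For a general $F$ we define
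\begin{equation}\label{Fk}
\widehat F_k(z)=\min_{y}\Big\{F(y)+\frac k2\,|z-y|^2\Big\},\qquad F_k(z)=\widehat F_k*\varrho_{1/k}(z)+\frac{|z|^2}k,
\end{equation}
where $\varrho_{1/k}$ is an even mollifier supported in $B_{1/k}$. The functions $\widehat F_k$ increase to $F$, they satisfy $0\le D^2\widehat F_k\le k$, and their Legendre transforms are $F^*+|\cdot|^2/(2k)$. Hence $F_k$ is regular and
\begin{equation}\label{Fkbounds}
\widehat F_k(z)\le F_k(z)\le F(z)+\frac{1+|z|^2}{k},\qquad M_{F_k^*}(t)\le M_{F^*}(t)+\frac{t^2}{2\,k}.
\end{equation}

\subsection{Some auxiliary regularity results}
For regular $F$ we write
\[
\Delta_Fu=\dv\nabla F(\nabla u).
\]
We use the standard theory of this uniformly elliptic operator \cite{Gi,GT}. If $\Omega$ is bounded and convex, $\varphi$ is Lipschitz and $f$ is bounded, then \eqref{P} has a unique solution, which is the weak solution of $\Delta_Fu=f$ in $\varphi+W^{1,2}_0(\Omega)$. It is continuous on $\overline\Omega$, it obeys the comparison principle and interior $C^{1,\alpha}$ estimates, and it depends continuously in $W^{1,2}$ on $f\in L^2$. It is smooth in $\Omega$ when $f$ is smooth, and up to the boundary when all the data are smooth.

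The next lemma is classical, see for example \cite{AM}. We write $z^\perp=(-z_2,z_1)$.

\begin{lm}\label{lm:nodal}
Let $F$ be regular and $\Omega\subset\R^2$ a bounded convex open set. Let $u_1,u_2\in C^\infty(\Omega)\cap C(\overline\Omega)$ satisfy $\Delta_Fu_1=\Delta_Fu_2$. Set $v=u_1-u_2$ and let $\psi$ be a {\rm stream function} of the pair $(u_1,u_2)$, that is,
\[
\nabla\psi=\big(\nabla F(\nabla u_1)-\nabla F(\nabla u_2)\big)^\perp.
\]
Then $v$ and $\psi$ satisfy the maximum and minimum principles. If $v$ is not constant and $\nabla v(x_0)=0$, then:
\begin{itemize}
\item[(i)] $v-v(x_0)$ is alternately positive and negative at four cyclically ordered points of $\partial\Omega$;
\item[(ii)] if $B\Subset\Omega$ is a disc containing $x_0$ and $\Theta=(v-v(x_0),\psi-\psi(x_0))$ does not vanish on $\partial B$, then $\deg(\Theta,B,0)\ge2$.
\end{itemize}
\end{lm}

\begin{proof}
Set $A=\int_0^1D^2F(\nabla u_2+s\,\nabla v)\,ds$. Then $\nabla\psi=(A\nabla v)^\perp$, and
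\[
\dv(A\nabla v)=0,\qquad \dv\big((\det A)^{-1}A\nabla\psi\big)=0.
\]
This gives the first assertion. Let $v$ be nonconstant. By the Hartman--Wintner theorem \cite{HW}, at every $x_1\in\Omega$ the Taylor expansion of $v-v(x_1)$ has a first nonzero term, of some degree $n\ge1$. In positively oriented linear coordinates in which $A(x_1)$ is scalar, this term is a harmonic polynomial, and the leading term of $\psi-\psi(x_1)$ is a positive multiple of its conjugate. Thus each zero of $\Theta$ is isolated and has index $n\ge1$. At $x_0$ we have $n\ge2$, which proves (ii).

Near $x_0$, the function $v-v(x_0)$ has alternating signs on $2n\ge4$ sectors. Take four consecutive ones, and the components of $\{x\in\overline\Omega:v(x)\ne v(x_0)\}$ which contain them. By the maximum principle, each component meets $\partial\Omega$. They are distinct: otherwise there would be a Jordan curve through $x_0$ on which $v-v(x_0)$ has one sign, enclosing points where it has the opposite sign. So $x_0$ is joined to $\partial\Omega$ by four arcs lying in these components and meeting only at $x_0$. Their endpoints satisfy (i).
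\end{proof}

\section{A Landau-type inequality}\label{sec:3}

We start with the topological part of the argument. Homology is taken with coefficients in $\mathbb Z/2\mathbb Z$.

\begin{lm}\label{lm:morse}
Let $\mathcal M$ be a smooth $4$-manifold without boundary, and let $\Phi\in C^\infty(\mathcal M)$ have compact sublevel sets. Assume that at every critical point in $\{\Phi\ge0\}$ the Hessian of $\Phi$ is positive definite on some $2$-plane. Let $T_0\subset\{\Phi=0\}$ and $T_1\subset\{\Phi<0\}$ be compact embedded surfaces without boundary, homologous in $\mathcal M$. Then $T_0$ contains no critical point of $\Phi$.
\end{lm}

\begin{proof}
Suppose that $m_0\in T_0$ is critical. In local coordinates, let $D$ be a small closed disc centered at $m_0$, lying in a $2$-plane on which the Hessian is positive definite. Then $\Phi>0$ on $D\setminus\{m_0\}$, and $\Phi\ge4\,\varepsilon$ on the circle $\partial D$ for some $\varepsilon>0$. Thus $D$ meets $T_0\cup T_1$ only at $m_0$. The intersection is transversal, because the Hessian vanishes on the tangent plane to $T_0$. Now $D\setminus\partial D$ is a properly embedded surface in $\mathcal M\setminus\partial D$, and its intersection number with the cycle $T_0+T_1$ is $1$. Therefore
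\begin{equation}\label{link}
T_0+T_1\ \text{ is not a boundary in }\ \mathcal M\setminus\partial D.
\end{equation}

By hypothesis, $T_0+T_1$ is a boundary in $\{\Phi<b\}$ for some $b>4\,\varepsilon$. Morse functions are dense in the strong $C^2$ topology \cite[Chapter 6]{Hi}. Hence there is a Morse function $\Psi$ with $|\Psi-\Phi|<\varepsilon$ on $\mathcal M$, whose critical points in the compact set $Z=\{0\le\Phi\le b+3\,\varepsilon\}$ all have index at most $2$. Indeed, along a sequence converging to $\Phi$ in $C^2$, critical points in $Z$ can only accumulate at critical points of $\Phi$ in $Z$, where the Hessian has two positive eigenvalues.

Choose regular values $a'\in(\varepsilon,2\,\varepsilon)$ and $b'\in(b+\varepsilon,b+2\,\varepsilon)$ of $\Psi$, and set $Y=\{\Psi\le a'\}$ and $Y'=\{\Psi\le b'\}$. Since $\{a'\le\Psi\le b'\}\subset Z$, up to homotopy $Y'$ is obtained from $Y$ by attaching cells of dimension at most $2$, see \cite[\S3]{Mil}. So $H_3(Y',Y)=0$, and the map $H_2(Y)\to H_2(Y')$ is injective. The cycle $T_0+T_1$ lies in $Y$ and bounds in $Y'$, hence it bounds in $Y$. As $Y\subset\{\Phi<3\,\varepsilon\}$ does not meet $\partial D$, this contradicts \eqref{link}.
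\end{proof}

Let $F$ be regular, with $F(0)=0$ and $\nabla F(0)=0$. Then $F^*\ge0=F^*(0)$. We set
\[
P(z)=F^*(\nabla F(z))=\langle\nabla F(z),z\rangle-F(z).
\]
By convexity, $P(t\,z)$ is a nondecreasing function of $t\ge0$. Inequality \eqref{landau} is the case $c=0$ of the following result.

\begin{teo}\label{teo:landau}
Let $F$ be as above, let $\mathbb T=\R^2/(L\,\mathbb Z)^2$ and $u\in C^\infty(\mathbb T)$. Let $c,\Lambda\ge0$ be such that $|\Delta_Fu|\le\Lambda$ on the set $\{P(\nabla u)>c\}$. Then
\[
P(\nabla u)\le c+\frac\Lambda2\,\osc u\qquad\text{on }\mathbb T.
\]
\end{teo}

\begin{proof}
If not, there are $x_0\in\mathbb T$ and $\mu>\Lambda/2$ such that $\tau=\nabla F(\nabla u(x_0))$ satisfies
\begin{equation}\label{contra}
F^*(\tau)>c+\mu\,\osc u.
\end{equation}
On $\mathcal M=\mathbb T\times\R^2$ we define
\[
\Phi(y,h)=u(y+h)-u(y)+\frac{F^*(\tau-\mu\,h)-F^*(\tau)}{\mu}.
\]
Its sublevel sets are compact. The tori $T_0=\mathbb T\times\{0\}$ and $T_1=\mathbb T\times\{\tau/\mu\}$ are homologous. We have $\Phi=0$ on $T_0$, while $\Phi<0$ on $T_1$ by \eqref{contra}. Moreover, $(y,h)$ is critical if and only if, with $x=y+h$,
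\begin{equation}\label{critical}
\nabla u(x)=\nabla u(y)=\nabla F^*(\tau-\mu\,h).
\end{equation}
In particular $(x_0,0)\in T_0$ is critical. This contradicts Lemma \ref{lm:morse}, once we check its assumption on the Hessian.

Let $(y,h)$ be a critical point with $\Phi(y,h)\ge0$, and let $z$ be the common value in \eqref{critical}. Then
\[
P(z)=F^*(\tau-\mu\,h)\ge F^*(\tau)-\mu\,\osc u>c.
\]
We set $A=D^2F(z)$, so that $D^2F^*(\tau-\mu\,h)=A^{-1}$, and
\[
X=A^{1/2}\,D^2u(x)\,A^{1/2},\qquad Y=A^{1/2}\,D^2u(y)\,A^{1/2}.
\]
The traces $\tr X=\Delta_Fu(x)$ and $\tr Y=\Delta_Fu(y)$ belong to $[-\Lambda,\Lambda]$. In the local coordinates $(x,y)$, the Hessian of $\Phi$ on the vector $(A^{1/2}\xi,A^{1/2}\eta)$ equals
\[
Q(\xi,\eta)=\langle X\xi,\xi\rangle-\langle Y\eta,\eta\rangle+\mu\,|\xi-\eta|^2.
\]
Consider the isomorphism $J(\xi,\eta)=(\xi^\perp,-\eta^\perp)$ of $\R^4$. Since $\langle X\xi,\xi\rangle+\langle X\xi^\perp,\xi^\perp\rangle=|\xi|^2\tr X$, and likewise for $Y$, for $(\xi,\eta)\ne0$ we get
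\[
Q(\xi,\eta)+Q\big(J(\xi,\eta)\big)=(2\,\mu+\tr X)\,|\xi|^2+(2\,\mu-\tr Y)\,|\eta|^2>0.
\]
If $Q$ were nonpositive on a subspace $V$ of dimension $3$, any nonzero vector of $V\cap J^{-1}V$ would violate this inequality. Hence $Q$ has at least two positive eigenvalues, as required.
\end{proof}

\section{A weaker result: the case of regular Lagrangians}\label{sec:4}

\begin{teo}\label{teo:regular}
Under the assumptions of the Main Theorem, suppose that $F$ is regular, and let $u$ be the solution of \eqref{P}. Then $\sigma=\nabla F(\nabla u)$ satisfies \eqref{Linfty} and \eqref{Lq}.
\end{teo}

We divide the proof into four steps. We set $d=\diam(\Omega)$. Until the end of Step 3 we assume that $f\in C^\infty(\overline\Omega)$, and we fix $\Lambda>0$ with $|f|\le\Lambda$.

\subsection{Step 1: affine boundary data}
For $\xi\in\R^2$, let $w_\xi$ be the solution of $\Delta_Fw=f$ in $\Omega$ with boundary values $\langle\xi,x\rangle$.

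\begin{prop}\label{prop:affine}
We have $|\nabla F(\nabla w_\xi)-\nabla F(\xi)|\le2\,d\,\Lambda$ in $\Omega$.
\end{prop}

\begin{proof}
By replacing $F(z)$ with $F(\xi+z)-F(\xi)-\langle\nabla F(\xi),z\rangle$, we may assume that $\xi=0$, $F(0)=0$ and $\nabla F(0)=0$. We may also assume that $\Omega$ is smooth. Indeed, the solutions on an exhaustion of $\Omega$ by smooth convex sets, extended by zero, form a minimizing sequence, and so they converge in $W^{1,2}_0(\Omega)$. We write $w=w_0$ and $m=\max|w|$, and we suppose $m>0$. Observe that the function $\widetilde w(x)=-w(-x)$ on $-\Omega$ satisfies $|\Delta_F\widetilde w|\le\Lambda$ and $\nabla\widetilde w(x)=\nabla w(-x)$. Thus every upper bound below applies to $\widetilde w$ too.

\smallskip\noindent{\it Barriers.}
For a unit vector $\nu$, let $g_\nu(t)=F(t\,\nu)$. Its Legendre transform $g_\nu^*$ is smooth, vanishes at $0$ and is strictly increasing on $[0,+\infty)$. From the definitions,
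\begin{equation}\label{slice}
g_\nu^*(\langle\tau,\nu\rangle)\le F^*(\tau)\qquad\text{for every }\tau\in\R^2.
\end{equation}
Let $y\in\partial\Omega$ be a point with inner normal $\nu$, and let $t(x)=\langle x-y,\nu\rangle$, so that $0<t\le d$ in $\Omega$. For $a>0$ we set
\[
W_a(x)=\frac{g_\nu^*(\Lambda\,a)-g_\nu^*\big(\Lambda\,(a-t(x))\big)}{\Lambda}.
\]
Then $\langle\nabla F(\nabla W_a),\nu\rangle=\Lambda\,(a-t)$, hence $\Delta_FW_a=-\Lambda$. Also, $W_a\ge0$ where $0\le t\le a$. By comparison, $w\le W_d$. Applying this to $\widetilde w$ as well, we find
\begin{equation}\label{height}
\Lambda\,m\le g_\nu^*(\Lambda\,d)\qquad\text{for every unit vector }\nu.
\end{equation}

Next, choose $a$ with $g_\nu^*(\Lambda\,a)=\Lambda\,m$. Then $W_a=m$ on $\{t=a\}$, so $w\le W_a$ in $\Omega\cap\{t<a\}$. Write $\nabla w(y)=\beta\,\nu$. If $\beta\ge0$, we deduce that $0\le g_\nu'(\beta)\le\Lambda\,a$, and thus $P(\beta\,\nu)=g_\nu^*(g_\nu'(\beta))\le\Lambda\,m$. If $\beta<0$, we use $\widetilde w$ at the point $-y$, where the inner normal is $-\nu$. In conclusion,
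\begin{equation}\label{boundaryP}
P(\nabla w)\le\Lambda\,m\qquad\text{on }\partial\Omega.
\end{equation}

\smallskip\noindent{\it Reduction to the torus.}
For small $\varepsilon>0$, let $\chi:\R\to[0,1]$ be smooth, equal to $0$ near $(-\infty,0]$ and to $1$ on $[\varepsilon,+\infty)$, with $|s\,\chi'(s)|\le\varepsilon$. Such a function exists because $1/s$ is not integrable at $0$. Let $\delta$ be the distance from $\partial\Omega$ and $w^\varepsilon=\chi(\delta)\,w\in C^\infty_0(\Omega)$. We regard $w^\varepsilon$ as a function on a large torus. Since $|w|\le C\,\delta$, we have $\nabla w^\varepsilon=\chi(\delta)\,\nabla w+O(\varepsilon)$. By \eqref{boundaryP} and the monotonicity of $P$ along rays,
\[
P(\nabla w^\varepsilon)\le\Lambda\,m+C\,\varepsilon\qquad\text{outside }\{x\in\Omega:\delta(x)>\varepsilon\},
\]
with $C$ independent of $\varepsilon$. Inside this set $w^\varepsilon=w$. We apply Theorem \ref{teo:landau} with $c=\Lambda\,m+C\,\varepsilon$, use that $\osc w^\varepsilon\le2\,m$, and let $\varepsilon\to0$. This gives $P(\nabla w)\le2\,\Lambda\,m$ in $\Omega$.

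Let $\tau$ be any value of $\nabla F(\nabla w)$. By \eqref{slice}, \eqref{height} and the convexity of $g_\nu^*$,
\[
g_\nu^*(\langle\tau,\nu\rangle)\le F^*(\tau)\le2\,\Lambda\,m\le2\,g_\nu^*(\Lambda\,d)\le g_\nu^*(2\,\Lambda\,d).
\]
Hence $\langle\tau,\nu\rangle\le2\,\Lambda\,d$ for every $\nu$, which is the claim.
\end{proof}

\subsection{Step 2: construction of tangent solutions}

\begin{lm}\label{lm:tangent}
For every $x_0\in\Omega$ and $z\in\R^2$ there exists $\xi\in\R^2$ with $\nabla w_\xi(x_0)=z$.
\end{lm}

\begin{proof}
The comparison principle gives $|w_\xi-w_{\xi'}|\le C\,|\xi-\xi'|$. By the interior $C^{1,\alpha}$ estimates, $\xi\mapsto\nabla w_\xi(x_0)$ is then continuous. So the map
\[
\tau\mapsto\nabla F\big(\nabla w_{\nabla F^*(\tau)}(x_0)\big)
\]
is continuous on $\R^2$, and by Proposition \ref{prop:affine} it is at bounded distance from the identity. By Brouwer's theorem it is onto. In particular it takes the value $\nabla F(z)$.
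\end{proof}

\subsection{Step 3: the $L^\infty$ estimate}
Fix $x_0\in\Omega$ and choose $\xi$ such that $v=u-w_\xi$ has a critical point at $x_0$. On $\partial\Omega$ we have $v-v(x_0)=\varphi-\ell$, where $\ell(x)=\langle\xi,x\rangle+v(x_0)$. Either $v$ is constant, or Lemma \ref{lm:nodal}\,(i) applies. In both cases, Lemma \ref{lm:three} gives $|\xi|\le K$. Then by Proposition \ref{prop:affine}
\[
|\sigma(x_0)|=|\nabla F(\nabla w_\xi(x_0))|\le|\nabla F(\xi)|+2\,d\,\Lambda\le S_K+2\,d\,\Lambda.
\]
This is \eqref{Linfty} for smooth $f$. The case $f\in L^\infty(\Omega)$ follows by mollifying $f$.

\subsection{Step 4: the $L^q$ estimate}
For $\lambda>0$, let $v$ be the minimizer of $\int_\Omega[F(\nabla v)+\lambda\,|v-u|]\,dx$ in $\varphi+W^{1,2}_0(\Omega)$. Its optimality condition reads
\[
\Delta_Fv=g,\qquad|g|\le\lambda,\qquad g=\lambda\,\sgn(v-u)\ \text{ on }E:=\{v\ne u\}.
\]
We test the difference of the equations for $v$ and $u$ with the truncation $\eta_\varepsilon$ of $(v-u)/\varepsilon$ at the levels $\pm1$. By monotonicity of $\nabla F$, we get $\int_\Omega(g-f)\,\eta_\varepsilon\,dx\le0$. Letting $\varepsilon\to0$,
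\begin{equation}\label{badset}
\lambda\,|E|\le\int_E|f|\,dx.
\end{equation}
Set $h=(|\sigma|-S_K)_+/(2\,d)$. Almost everywhere outside $E$ we have $\nabla u=\nabla v$, and so $h\le\lambda$ by Step 3 applied to $v$. Let $h^\sharp$ and $f^\sharp$ be the decreasing rearrangements of $h$ and $|f|$. If $\lambda>t^{-1}\int_0^tf^\sharp$, then \eqref{badset} forces $|E|<t$, hence $h^\sharp(t)\le\lambda$. We have proved that
\[
h^\sharp(t)\le\frac1t\int_0^tf^\sharp(s)\,ds\qquad\text{for every }t>0.
\]
Hardy's inequality now gives \eqref{Lq}, and Theorem \ref{teo:regular} is proved.

\section{Proof of the Main Theorem}\label{sec:5}

\subsection{Step 1: reduction to regular problems}
Let $F_k$ be given by \eqref{Fk}, and let $f_k$ be the mollifications of $f$, extended by zero. Let $u_k$ be the solution of \eqref{P} for $F_k$ and $f_k$, and set $\sigma_k=\nabla F_k(\nabla u_k)$. By \eqref{Fkbounds} and convexity, $F_k\to F$ uniformly near $\{|z|\le K\}$. Hence the gradients of $F_k$ are bounded on this set and their limits are subgradients of $F$, so that
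\[
\limsup_{k\to\infty}\,\max_{|z|\le K}|\nabla F_k(z)|\le S_K.
\]
By Theorem \ref{teo:regular}, $\{\sigma_k\}$ is bounded in $L^\infty$. By \eqref{sub2} and \eqref{Fkbounds}, so is $\{\nabla u_k\}$. Up to a subsequence, $u_k$ converges uniformly to a Lipschitz function $u$ with $u=\varphi$ on $\partial\Omega$, and $(\nabla u_k,\sigma_k)$ converges $*$-weakly in $L^\infty$ to a pair $(\nabla u,\sigma)$. We have $\dv\sigma=f$, while \eqref{Linfty} and \eqref{Lq} hold by lower semicontinuity.

\subsection{Step 2: passage to the limit}
By the equations,
\[
\int_\Omega\langle\sigma_k,\nabla u_k\rangle\,dx=\int_\Omega\big[\langle\sigma_k,\nabla\varphi\rangle-f_k\,(u_k-\varphi)\big]\,dx\longrightarrow\int_\Omega\langle\sigma,\nabla u\rangle\,dx.
\]
Moreover, $F_k\ge\widehat F_j$ for $k\ge j$. By lower semicontinuity for fixed $j$, followed by monotone convergence, $\liminf_k\int_\Omega F_k(\nabla u_k)\ge\int_\Omega F(\nabla u)$. For a bounded measurable field $Z$, we integrate the inequality $F_k(Z)\ge F_k(\nabla u_k)+\langle\sigma_k,Z-\nabla u_k\rangle$ and use \eqref{Fkbounds}. In the limit,
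\[
\int_\Omega F(Z)\,dx\ge\int_\Omega\big[F(\nabla u)+\langle\sigma,Z-\nabla u\rangle\big]\,dx.
\]
The choice $Z=0$ shows that $F(\nabla u)\in L^1(\Omega)$. We then take $Z$ constant on a small disc around a Lebesgue point, and equal to $\nabla u$ elsewhere. This gives $\sigma\in\partial F(\nabla u)$ almost everywhere.

\subsection{Step 3: conclusion}
Since $\sigma$ is bounded and $\dv\sigma=f$, for every $v\in\varphi+W^{1,1}_0(\Omega)$ we have
\[
\mathcal F(v)-\mathcal F(u)=\int_\Omega\big[F(\nabla v)-F(\nabla u)-\langle\sigma,\nabla v-\nabla u\rangle\big]\,dx.
\]
The integrand is nonnegative, so $u$ solves \eqref{P}. If $v$ is another solution, the integrand vanishes, which implies that $\sigma\in\partial F(\nabla v)$ almost everywhere. By \eqref{sub2}, $\nabla v$ is bounded. This proves the Main Theorem.

\section{Local minimizers}\label{sec:6}

\subsection{An a priori estimate}
There is now no boundary datum to which Lemma \ref{lm:three} could be applied. We use the second part of Lemma \ref{lm:nodal} instead.

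\begin{prop}\label{prop:interior}
Let $F\ge0$ be regular. Let $u\in C^\infty(\overline{B_1})$ satisfy $|\Delta_Fu|\le\Lambda$ and $\osc u\le L$ in the unit disc centered at $0$, where $\Lambda,L>0$. Then
\[
|\nabla F(\nabla u(0))|\le2\,\Gamma+\frac{M_F(32\,L)+M_{F^*}(3\,\Gamma)}{8\,L},\qquad\text{with }\ \Gamma=17\,\frac{M_F(3\,L)}{L}+60\,\Lambda.
\]
\end{prop}

\begin{proof}
We set $f=\Delta_Fu$, $\sigma=\nabla F(\nabla u)$ and $\tau=\sigma(0)$. We may assume $0\le u\le L$. We argue by contradiction and suppose that $|\tau|$ exceeds the stated bound. Since $M_F\ge F(0)\ge-M_{F^*}$, in particular $|\tau|>2\,\Gamma$.

\smallskip\noindent{\it An integral bound.}
Let $b(x)=L\,(2\,|x|-1)$. The function $(u-b)_+$ vanishes on $\partial B_1$, is positive in $B_{1/2}$ and is at most $2\,L$. We use it as a test function. By \eqref{sub1} with $t=3\,L$,
\[
\int_{\{u>b\}}\big[L\,|\sigma|-M_F(3\,L)\big]\,dx\le\int_{\{u>b\}}\langle\sigma,\nabla u-\nabla b\rangle\,dx\le2\,\pi\,L\,\Lambda.
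\]
As $|B_{1/2}\setminus B_{1/4}|=3\pi/16$, there is $r\in(1/4,1/2)$ such that
\begin{equation}\label{circle}
\frac1{2\,\pi\,r}\int_{\partial B_r}|\sigma|\,d\mathcal H^1\le\frac{16}3\left(\frac{M_F(3\,L)}L+2\,\Lambda\right).
\end{equation}

\smallskip\noindent{\it The stream function.}
Proposition \ref{prop:affine} and Lemma \ref{lm:tangent} provide two solutions $w$ and $\overline w$ of $\Delta_Fw=f$ in $B_1$ such that
\[
\nabla w(0)=\nabla u(0),\qquad|\nabla F(\nabla w)-\tau|\le8\,\Lambda,\qquad|\nabla F(\nabla\overline w)|\le4\,\Lambda.
\]
Here $\overline w=w_\xi$, where $\xi$ is the minimum point of $F$. Let $\psi$, $\psi_1$, $\psi_2$ be the stream functions of the pairs $(w,u)$, $(w,\overline w)$, $(u,\overline w)$ which vanish at $0$. Then $\psi=\psi_1-\psi_2$. On $\partial B_r$ we have $|\psi_1-\langle\tau^\perp,x\rangle|\le12\,\Lambda\,r$. By the maximum principle $\psi_2$ vanishes somewhere on $\partial B_r$, so that on this circle
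\[
|\psi_2|\le\frac12\int_{\partial B_r}(|\sigma|+4\,\Lambda)\,d\mathcal H^1.
\]
Together with \eqref{circle}, these two estimates give
\begin{equation}\label{psi}
|\psi(x)-\langle\tau^\perp,x\rangle|\le\Gamma\,r\qquad\text{for }x\in\partial B_r.
\end{equation}

\smallskip\noindent{\it The difference $v=w-u$.}
We claim that for $x\in\partial B_r$
\begin{equation}\label{sign}
|\langle\tau^\perp,x\rangle|\le\Gamma\,r\quad\Longrightarrow\quad\big(v(x)-v(0)\big)\,\langle\tau,x\rangle>0.
\end{equation}
Since $|\tau|>2\,\Gamma$, such a point can be written as $x=\lambda\,(\tau+\zeta)$, with $\zeta\perp\tau$, $|\lambda|\ge r/(2\,|\tau|)$ and $|\zeta|\le2\,\Gamma$. Let $z$ be any value of $\nabla w$, and $\tau'=\nabla F(z)$. Then $|\tau'|\ge|\tau|/2$ and $|\tau+\zeta-\tau'|\le3\,\Gamma$. By \eqref{sub1} with $t=32\,L$,
\[
\begin{split}
\langle z,\tau+\zeta\rangle&\ge F(z)+16\,L\,|\tau|-M_F(32\,L)-3\,\Gamma\,|z|\\
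&\ge16\,L\,|\tau|-M_F(32\,L)-M_{F^*}(3\,\Gamma)>8\,L\,|\tau|.
\end{split}
\]
Integrating along the segment $[0,x]$, we get $\sgn(\lambda)\,(w(x)-w(0))>4\,L\,r>L$. As $\osc u\le L$, this proves \eqref{sign}.

\smallskip\noindent{\it Conclusion.}
By \eqref{psi} and \eqref{sign}, the linear homotopy between $\Theta=(v-v(0),\psi)$ and the map $x\mapsto(\langle\tau,x\rangle,\langle\tau^\perp,x\rangle)$ has no zeros on $\partial B_r$. Hence $\deg(\Theta,B_r,0)=1$. But $v$ is not constant and $\nabla v(0)=0$. This contradicts Lemma \ref{lm:nodal}\,(ii).
\end{proof}

\subsection{Proof of Theorem \ref{teo:local}}
By translating and replacing $u$ and $f$ with $u(R\,x)/R$ and $R\,f(R\,x)$, we can take $B_R$ to be the unit disc. We denote by $C$ constants which depend only on upper bounds for $\kappa=\|\nabla u\|_{L^1(B_1)}$, for $\|f\|_{L^\infty(B_1)}$ and for the functions $M_F$ and $M_{F^*}$.

Let $\varphi_j$ be mollifications of $u$. By Fubini's theorem and Fatou's lemma, there are $\rho\in(1/2,1)$ and a subsequence such that
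\[
\osc_{\partial B_\rho}\varphi_j\le\frac12\int_{\partial B_\rho}|\nabla\varphi_j|\,d\mathcal H^1\le\kappa+1.
\]
We take $F_k$ and $f_k$ as in Section \ref{sec:5}, on the set $B_\rho$. Let $U_{j,k}$ and $w_k$ be the solutions of $\Delta_{F_k}U=f_k$ with boundary values $\varphi_j$ and $0$ respectively. By comparison, $\osc(U_{j,k}-w_k)\le\kappa+1$. By Theorem \ref{teo:regular}, \eqref{sub2} and \eqref{Fkbounds}, we have $|\nabla w_k|\le C$. Thus $\osc U_{j,k}\le C$. We apply Proposition \ref{prop:interior}, rescaled to the discs of radius $1/4$ with center in $B_{1/4}$. Using \eqref{sub2} again, we obtain
\begin{equation}\label{Ujk}
|\nabla U_{j,k}|\le C\qquad\text{in }B_{1/4}.
\end{equation}

A smooth function on a circle satisfies the bounded slope condition \cite[Chapter 1]{Gi}. So by Section \ref{sec:5}, as $k\to\infty$ a subsequence of $U_{j,k}$ converges to a solution $U_j$ of \eqref{P} on $B_\rho$ with datum $\varphi_j$. With $\mathcal F$ computed on $B_\rho$, Jensen's inequality gives
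\[
\limsup_{j\to\infty}\mathcal F(U_j)\le\limsup_{j\to\infty}\mathcal F(\varphi_j)\le\mathcal F(u).
\]
By superlinearity and Poincar\'e's inequality, a subsequence of $U_j$ converges weakly in $W^{1,1}(B_\rho)$ to some $U\in u+W_0^{1,1}(B_\rho)$. This function satisfies \eqref{Ujk} and $\mathcal F(U)\le\mathcal F(u)$.

Thus $U$ and $u$ solve the same convex problem. It follows that $F$ is affine on the segment $[\nabla U(x),\nabla u(x)]$ for almost every $x$. A subgradient at the midpoint of this segment is then a subgradient at both endpoints. The two inequalities \eqref{sub2} give $|\nabla u|\le C$ almost everywhere in $B_{1/4}$.

Finally, let $c_0\,|z|^p\le F(z)\le|z|^p$. Then $M_F$ and $M_{F^*}$ are bounded in terms of $p$ and $c_0$. For $\lambda>0$, the function $u/\lambda$ is a local minimizer for $\lambda^{-p}F(\lambda\,\cdot)$ and $\lambda^{1-p}f$, and the new Lagrangian satisfies the same bounds. Taking any $\lambda$ larger than the square bracket in \eqref{pgrowth}, we get $|\nabla u|\le C(p,c_0)\,\lambda$ in $B_{1/4}$. This proves \eqref{pgrowth}. \qed

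\section{More general lower order terms}\label{sec:7}

Let $G:\Omega\times\R\to\R$ be a Carath\'eodory function with $G(\cdot,0)\in L^1(\Omega)$ and
\[
|G(x,s)-G(x,s')|\le\Lambda\,|s-s'|\qquad\text{for a.e. }x\in\Omega\text{ and all }s,s'\in\R.
\]
We do not assume that $G$ is convex or differentiable in $s$.

\begin{teo}
Let $\Omega$, $\varphi$ and $F$ be as in the Main Theorem. Then every minimizer $u$ of $\int_\Omega[F(\nabla u)+G(x,u)]\,dx$ in $\varphi+W^{1,1}_0(\Omega)$ is Lipschitz continuous, and there is $\sigma\in\partial F(\nabla u)$ with $|\dv\sigma|\le\Lambda$ and $|\sigma|\le S_K+2\,\Lambda\,\diam(\Omega)$. Likewise, Theorem \ref{teo:local} holds for local minimizers of this functional, with $\Lambda$ in place of $\|f\|_{L^\infty}$.
\end{teo}

\begin{proof}
Let $I(v)=\int_\Omega F(\nabla v)\,dx$ on $\varphi+W^{1,1}_0(\Omega)$, and $I=+\infty$ on the rest of $L^1(\Omega)$. By the Main Theorem, $I$ is not identically $+\infty$. The minimality of $u$ gives
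\[
I(u)\le I(v)+\Lambda\,\|v-u\|_{L^1(\Omega)}\qquad\text{for every }v\in L^1(\Omega).
\]
Both terms on the right are convex in $v$, and the second one is continuous. By the sum rule for subdifferentials, there is $f\in L^\infty(\Omega)$ with $|f|\le\Lambda$ and $-f\in\partial I(u)$. This means that $u$ solves \eqref{P}, and the Main Theorem applies. For local minimizers, we argue in the same way on a disc slightly larger than $B_R$.
\end{proof}

\appendix

\section{Minimizers which are not Lipschitz}

In this appendix we prove Proposition \ref{prop:examples}. We write $z=(z',z_N)$, and we denote by $\med(\cdot,\cdot,\cdot)$ the median of three numbers. For $0\le\varepsilon\le1/2$, with $\varepsilon=0$ if $N=2$, we set
\[
h_\varepsilon(z)=\max\big\{0,\ z_N,\ \varepsilon\,(|z_1|+|z_2|+z_N)\big\}.
\]
This function is convex and positively $1$-homogeneous, and
\begin{equation}\label{hflat}
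h_\varepsilon(z)=(z_N)_+\qquad\text{if }|z_N|\ge2\,|z'|.
\end{equation}

\subsection{A building block}
The next lemma says that a small load can raise the stress from $0$ to $e_N$.

\begin{lm}\label{lm:block}
Let $q<\infty$ if $N=2$, and $q=\infty$ if $N\ge3$. For every $\delta>0$ there exist $\varepsilon$ as above, a $(1/4)$-Lipschitz function $U$ on $\R^N$ with $U(0)=0$, and a vector field $\Sigma$ vanishing outside the unit ball, such that:
\begin{itemize}
\item[(a)] $\Sigma\in\partial h_\varepsilon(\nabla U)$ a.e. and $\|\dv\Sigma\|_{L^q(\R^N)}\le\delta$;
\item[(b)] on some ball, $\nabla U$ is a constant positive multiple of $e_N$, and thus $\Sigma=e_N$.
\end{itemize}
\end{lm}

\begin{proof}
For $N=2$, let $\kappa>0$ be small and let $\zeta\in C^\infty_0((-1/2,1/2);[0,1])$ be equal to $1$ on $[0,1/4]$. It is enough to take
\[
U=\tfrac14\,\min\{(\kappa-|x_1|)_+,(x_2)_+\},\qquad\Sigma=1_{\{|x_1|<\kappa\}}\,\zeta(x_2)\,e_2.
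\]

Now let $N\ge3$. By homogeneity and scaling, we only need to bound the Lipschitz constant of $U$ and the support of $\Sigma$ independently of $\delta$. We will do this for $N=3$, with $|U|\le1$. For $N>3$ one then takes $\eta\,U$ and $\widetilde\eta\,\Sigma$, where $U$ and $\Sigma$ depend on $(x_1,x_2,x_N)$, while $\eta$ and $\widetilde\eta$ are cut-off functions of the other variables, with $\eta=1$ near $0$ and $\widetilde\eta=1$ on the support of $\eta$. So let $N=3$, with coordinates $(x,y,t)$.

\smallskip\noindent{\it Part I: a divergence free field.}
Consider the polytope
\[
\mathcal C=\big\{|x|+|y|<1,\ \ |x|+2\,|y|<3+t,\ \ 2\,|x|+|y|<3-t\big\},
\]
and the functions
\[
a(t)=\min\Big\{1,\,3+t,\,\frac{3-t}2\Big\}_+,\qquad b(t)=a(-t),\qquad\rho(t)=\min\{1,\,3-|t|\}_+.
\]
We have $a,b\le\rho$, with $a=\rho$ for $t\le1$ and $b=\rho$ for $t\ge-1$. The section of $\mathcal C$ at height $t$ lies in $\{|x|+|y|<\rho\}$, and it meets the two axes along $\{|x|<a\}$ and $\{|y|<b\}$. We define
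\[
\theta=1_{\mathcal C},\qquad s=(1-\theta)\,\big(\sgn(y+b\,\sgn x),\ \sgn(x-a\,\sgn y)\big).
\]
The piecewise constant field $(s,\theta)$ is divergence free. Indeed, outside $\overline{\mathcal C}$ the component $s_1$ is locally independent of $x$, and $s_2$ of $y$. Across the faces of $\mathcal C$ in $\{x>0,\,y>0\}$, the field jumps by $(1,-1,-1)$. This vector is orthogonal to the normals $(1,1,0)$, $(1,2,-1)$ and $(2,1,1)$. In the other quadrants the jump is $(\sgn x,-\sgn y,-1)$ and the computation is the same.

\smallskip\noindent{\it Part II: a potential.}
Let $\alpha(t)$ and $\beta(t)$ be determined by
\[
\alpha-\beta=\rho,\qquad\alpha=t+\tfrac12\ \text{ for }t\le1,\qquad\beta=t-\tfrac12\ \text{ for }t\ge-1.
\]
Then $\alpha',\beta'\in\{0,1\}$. Moreover $t/2<\alpha$ exactly when $t>-1$, and $\beta<t/2$ exactly when $t<1$. We set
\[
V=\max\Big\{\min\{\beta+x,\alpha+y\},\ \min\{\beta-x,\alpha-y\},\ \min\{t/2,\alpha-|y|\}\Big\},
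\]
and we claim that almost everywhere
\begin{equation}\label{calibration}
\langle\nabla V,(s,\theta)\rangle=\max\{|V_x|+|V_y|,\,V_t\}.
\end{equation}
We may assume that the five numbers $\beta\pm x$, $\alpha\pm y$ and $t/2$ are distinct. Since $V$ and $\theta$ are even in $(x,y)$ and $s$ is odd, there are three cases.
\begin{itemize}
\item[{\it A.}] $V=t/2$. Then $\beta+|x|<t/2<\alpha-|y|$. Hence $|t|<1$ and $|x|+|y|<1$, so that $\theta=1$.
\item[{\it B.}] $V=\beta+x$. Then $x-y<\rho$. If $x+y>\rho$, we have $\theta=0$ and $y>|x-\rho|$, so that $s_1=1$. If $x+y<\rho$, then $\beta+x<\alpha-|y|$, and comparison with the other two minima gives $x>0$ and $t/2<\beta+x<\alpha$. So $t>-1$, whence $\beta'=1$ and $|y|<\rho=b$. Thus $\nabla V=(1,0,1)$ and $s_1+\theta=1$.
\item[{\it C.}] $V=\alpha+y$. Comparison with the second minimum gives $y>0$ or $x+y>-\rho$. If $x-y>\rho$, we have $\theta=0$, and either $y>0$ and $x>\rho$, or $y<0$ and $x>0$. So $s_2=1$. If $x-y<\rho$, then $V$ is given by the third minimum. Hence $y<0$, $|x|+|y|<\rho$ and $\beta<\alpha+y<t/2$. So $t<1$, whence $\alpha'=1$ and $|x|<\rho=a$. Thus $\nabla V=(0,1,1)$ and $s_2+\theta=1$.
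\end{itemize}
In all cases \eqref{calibration} holds. Observe also that $V=t/2$ near the origin.

\smallskip\noindent{\it Part III: concentration and cut-off.}
For $n\ge3$, let $H(z)=\max\{|z_1|+|z_2|,\,n\,z_3,\,-z_3\}$ and
\[
V_n(x,y,t)=\frac{V(n\,x,n\,y,t)}n,\qquad X_n(x,y,t)=(s,n\,\theta)(n\,x,n\,y,t).
\]
Recall that $X\in\partial H(z)$ if and only if $X\in\partial H(0)$ and $\langle X,z\rangle=H(z)$. Hence $\dv X_n=0$ and $X_n\in\partial H(\nabla V_n)$. Let $V_\infty=\sgn(xy)\min\{|x|,|y|\}$. For $|t|\le3$ we have $|V_n-V_\infty|\le1$, and for $t=\pm3$ this difference is constant. For $|t|>3$ we have $X_n=(\sgn y,\sgn x,0)$.

We set $m=\max\{|x|,|y|\}$, $\bar t=\med(-3,t,3)$, $c(x)=\med(-1,4-|x|,1)$, and
\[
\begin{split}
U&=\med\Big(-1,\ \min\{V_n(x,y,\bar t\,),\,7-m\}+\bar t-t,\ 1\Big),\\
Y&=\med(-1,x+y,1)\,\big(c(x),c(y),0\big).
\end{split}
\]
We claim that almost everywhere $\partial H(\nabla U)$ contains
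\[
\begin{gathered}
X_n\ \text{ on }\{m<5,\,|t|<4\},\qquad Y\ \text{ on }\{m>4,\,|t|<4\},\\
-e_3\ \text{ on }\{|t|>3\}\cup\{m>8\}.
\end{gathered}
\]
The three fields take values in $\partial H(0)$, so we only have to consider points where $|U|<1$. If $|t|>3$, then $|U_x|+|U_y|=1$ and $U_t=-1$ at such points, while there are none with $|t|\le3$ and $m>8$. This proves the third claim. If $|t|<4$, then $|\min\{V_n,7-m\}|<2$. For $m<5$ the minimum is therefore $V_n$, which gives the first claim. For the second one, suppose that $x=m>4$, the other three sectors being analogous. Then $V_\infty=y>-3$, so $x+y>1$. If the minimum is $V_n$, then $|y|<3$, $V_n=y+\alpha/n$ and $c(y)=1$. If it is $7-x$, then $x>5$ and $c(x)=-1$. In both cases $\langle Y,\nabla U\rangle=1=H(\nabla U)$.

Take smooth cut-off functions $\chi(x,y)$ and $\lambda(x,y,t)$, independent of $n$. The first equals $1$ on $\{m\le4\}$ and is supported in $\{m<5\}$. The second equals $1$ on $\{m\le8,\,|t|\le3\}$ and is supported in $\{m<9,\,|t|<4\}$. By convexity of subdifferentials,
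\[
X:=\lambda\,\chi\,X_n+\lambda\,(1-\chi)\,Y-(1-\lambda)\,e_3\in\partial H(\nabla U).
\]
Since $|X_n|\le\sqrt2$ wherever $\nabla(\lambda\,\chi)\ne0$, we have $|\dv X|\le C$ with $C$ independent of $n$. Let $\varepsilon=1/(n+1)$, so that $h_\varepsilon(z)=\varepsilon\,(H(z)+z_3)$. The field $\Sigma=\varepsilon\,(X+e_3)$ is supported in the support of $\lambda$, and it satisfies (a) for large $n$. Finally $U=t/(2\,n)$ near the origin, which gives (b).
\end{proof}

\subsection{Proof of Proposition \ref{prop:examples}}
The Lagrangian will be
\[
F(z)=\sum_{j\ge1}h_{\varepsilon_j}(z-j\,e_N)+(|z'|-1)_+^2+(-z_N-1)_+^2,
\]
with $\varepsilon_j$ chosen below. Since $(z_N)_+\le h_\varepsilon(z)\le(z_N+2\,|z'|)_+$, the sum is locally finite and $F$ has quadratic growth. By \eqref{hflat}, the following facts hold on neighborhoods which do not depend on the sequence $\{\varepsilon_j\}$:
\begin{itemize}
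\item $\nabla F=0$ near $0$, and $\nabla F=(j-1)\,e_N$ near $\gamma\,e_N$ if $j-1<\gamma<j$;
\item $\partial F(z)=(j-1)\,e_N+\partial h_{\varepsilon_j}(z-j\,e_N)$ if $|z-j\,e_N|\le1/4$.
\end{itemize}
We construct by induction $\varepsilon_j$, a Lipschitz function $u_j$, a field $\sigma_j\in\partial F(\nabla u_j)$ and a ball $D_j$ on which $\sigma_j=j\,e_N$ and $\nabla u_j=\gamma_j\,e_N$, where $j<\gamma_j<j+1$ for $j\geq1$. We start from $u_0=0$, $\sigma_0=0$, $\gamma_0=0$ and any ball $D_0\Subset\Omega$.

At step $j$, we place the origin at the center of $D_{j-1}$ and call $R$ its radius. We choose $\kappa\in(0,1)$ such that $F$ is affine within distance $2\,\kappa$ of $\gamma_{j-1}\,e_N$, and then $r>0$ with $2\,r<\kappa\,(R-r)$. Next we take $\varepsilon_j$, $U$ and $\Sigma$ from Lemma \ref{lm:block}, in such a way that $f_j=\dv[\Sigma(x/r)]$ has norm at most $2^{-j}$, in $L^j$ if $N=2$ and in $L^\infty$ if $N\ge3$. We set
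\[
\omega(x)=\kappa\,(R-|x|)_+,\qquad g(x)=(j-\gamma_{j-1})\,x_N+r\,U(x/r),
\]
and
\[
u_j=u_{j-1}+\med(-\omega,g,\omega),\qquad\sigma_j=\sigma_{j-1}+\Sigma(x/r).
\]
Nothing changes outside $D_{j-1}$. Since $|g(x)|\le2\,|x|$, the set $\{|g|<\omega\}$ contains $\{|x|\le r\}$. On $\{|g|<\omega\}$ we have $\nabla u_j=j\,e_N+\nabla U(x/r)$. On the rest of $D_{j-1}$ we have $\sigma_j=(j-1)\,e_N$ and $|\nabla u_j-\gamma_{j-1}\,e_N|\le\kappa$. In both cases $\sigma_j\in\partial F(\nabla u_j)$ almost everywhere. Finally, we choose $D_j$ compactly contained in the rescaled ball of Lemma \ref{lm:block}\,(b), with $|D_j|\le2^{-j}$.

We have $|\nabla u_j-\nabla u_{j-1}|+|\sigma_j-\sigma_{j-1}|\le C\,1_{D_{j-1}}$. So $u_j\to u$ in $W^{1,2}_0(\Omega)$ and $\sigma_j\to\sigma$ in $L^2(\Omega)$, and at almost every point both sequences are eventually constant. Hence \eqref{EL} holds with $f=\sum_jf_j$, which has the required integrability. Competitors with finite energy belong to $W^{1,2}_0(\Omega)$. Thus the argument of Step 3 in Section \ref{sec:5} shows that $u$ solves \eqref{P}, and that $\sigma\in\partial F(\nabla v)$ for every solution $v$. For each $j$ we have $\sigma=j\,e_N$ on a subset of $D_0$ of positive measure. By \eqref{sub2}, $\nabla v$ is unbounded in $D_0$. \qed

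\end{document}
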